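\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{thm}

\newcommand{\emphbf}[1]{\emph{\textbf{#1}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mono}{Mono}
\DeclareMathOperator{\Gproj}{Gproj}
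\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Tame and wild extension closed subcategories]{Tame and wild type for monomorphism categories and other extension closed subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tame--wild dichotomy for every category of finite dimensional modules which is closed under extensions and direct summands, over any finitely generated algebra over an algebraically closed field. This includes the monomorphism categories of all generalised species and the Gorenstein projective modules over all finite dimensional algebras. Over an arbitrary field, we show that such categories satisfy the first Brauer--Thrall conjecture and Smal\o's induction step for the second. In the wild case our representation embedding has, up to multiplicity, a left inverse given by first order formulas. This proves Prest's conjecture that wild algebras have an undecidable theory of modules.
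\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field and let $\Lambda$ be a generalised species on a finite quiver, given by finite dimensional algebras $\Lambda_\mathtt{i}$ at the vertices and finite dimensional bimodules $\Lambda_\alpha$ on the arrows. The monomorphism category $\Mono(\Lambda)$ consists of the finite dimensional representations $M$ for which all the maps
\[
M_{\mathtt{i},\mathrm{in}}\colon \bigoplus_{t(\alpha)=\mathtt{i}}\Lambda_\alpha\otimes_{\Lambda_{s(\alpha)}}M_{s(\alpha)}\to M_\mathtt{i}
\]
are injective. The basic example is the category of submodule embeddings over $k[T]/(T^n)$. It is of finite type for $n\leq5$, tame for $n=6$ and wild for $n\geq7$, see \cite{Sim02,RS06,RS08}, and see \cite{Sch26} for Birkhoff's original problem on abelian groups. Gao, K\"ulshammer, Kvamme and Psaroudakis \cite{GKKP19} extended the Auslander--Reiten theory of this example to dualisable species on acyclic quivers, by identifying $\Mono(\Lambda)$ with a category of relative Gorenstein projective objects.

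A main purpose of this theory is to understand the indecomposable objects, so one would like to know whether the pattern finite--tame--wild is a general one. For the category of all modules over a finite dimensional algebra this is the content of the theorems of Roiter \cite{Roi68}, Smal\o\ \cite{Sma80} and Drozd \cite{Dro80,CB88}. Their usual proofs need almost split sequences or a translation into a free bocs. For the category $\Gproj A$ of Gorenstein projective modules over an arbitrary algebra neither is at hand: it is cut out by infinitely many conditions and need not be contravariantly finite, see \cite{CPST08}. We show that closure under extensions is enough.

Let $A$ be a finitely generated $k$-algebra, and $\modu A$ its category of finite dimensional modules. We call a subcategory $\X\subseteq\modu A$ \emphbf{closed} if it is closed under extensions and direct summands. Put $\Sigma=k\langle a,b\rangle$. For algebraically closed $k$ we say that $\X$ is
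\begin{itemize}
\item \emphbf{tame} if for each $d$ the indecomposables of dimension $d$ in $\X$ occur in finitely many algebraic families of $A$-modules, each with at most one parameter;
\item \emphbf{wild} if there is an $A$-$\Sigma$-bimodule $\mathcal{W}$, free of finite rank over $\Sigma$, such that $\mathcal{W}\otimes_\Sigma-$ maps $\modu\Sigma$ into $\X$, preserves indecomposability and reflects isomorphism classes.
\end{itemize}

\begin{theorem}[Theorem \ref{dichotomy}]\label{thmA}
Let $A$ be a finitely generated algebra over an algebraically closed field. Every closed subcategory $\X\subseteq\modu A$ is either tame or wild, and not both. In the wild case $\mathcal{W}$ can be chosen with the following additional properties.
\begin{enumerate}[(i)]
\item The modules $\mathcal{W}\otimes_\Sigma X$, for $X\in\modu\Sigma$, are direct summands of iterated self-extensions of a single indecomposable in $\X$.
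\item There are a definable functor $F$ and $m\geq1$ such that $F(\mathcal{W}\otimes_\Sigma X)\cong X^m$ for every $\Sigma$-module $X$, of any dimension.
\end{enumerate}
\end{theorem}

A definable functor is one given by positive primitive formulas, see Definition \ref{definable}. The parameter curves in the tame case need not be rational, as the coordinate ring of an affine elliptic curve shows. For $\X=\modu A$ with $A$ finite dimensional, Drozd's theorem does give rational curves. We neither use that theorem nor recover this part of it.

The second result concerns the border between finite and infinite type.

\begin{theorem}[Theorem \ref{brauerthrall}]\label{thmB}
Let $A$ be a finitely generated algebra over any field, and let $\X\subseteq\modu A$ be closed. If $\X$ has infinitely many indecomposables of one dimension, then this happens in infinitely many dimensions. In particular, if the indecomposables in $\X$ have bounded dimension, then there are only finitely many.
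\end{theorem}

Both theorems apply to $\Mono(\Lambda)$, with oriented cycles and arbitrary bimodules allowed. They also apply to $\Gproj A$, to all torsion classes, and to the modules of finite projective dimension. For $\Gproj A$, Theorem \ref{thmB} says that every CM-bounded finite dimensional algebra is CM-finite. For algebras over fields this answers one of the open problems listed by Chen \cite{Che17}.

Prest conjectured that the theory of modules over a wild finite dimensional algebra is undecidable, see \cite{Pre88,GP16}. Gregory and Prest \cite{GP16} proved this for finitely controlled wild algebras. Theorem \ref{thmA}(ii) gives the general case.

\begin{theorem}[Corollary \ref{undecidable}]\label{thmC}
Let $A$ be a finitely generated algebra over an algebraically closed field. If $\modu A$ is wild, then the first order theory of $A$-modules is undecidable.
\end{theorem}

We mention the closest earlier results known to us. The dichotomy was proved for Cohen--Macaulay modules over curve singularities \cite{DG92} and for modules filtered by standard modules \cite{BPS24}. For some series of monomorphism categories it was established in \cite{Sim02,BBOS20}; the survey \cite{Kva24} gives a correction and references for Brauer--Thrall theorems in this setting. Iovanov \cite{Iov18} proved a dichotomy for infinite dimensional algebras through their finite dimensional quotients. Versions of the first Brauer--Thrall conjecture were obtained by Ringel \cite{Rin12} for subcategories closed under submodules, and by Schlegel \cite{Sch25} for constructible subcategories. The latter paper, which also treats Smal\o's step, combines families of modules with model theory, as we do. Our subcategories are subject to no constructibility or approximation hypothesis.

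The method is to regard the generic fibre of a family, which is a module over $A\otimes K$ for a function field $K$, merely as an $A$-module. It then has finite length over its endomorphism ring, as in Crawley-Boevey's theory of generic modules \cite{CB92}. Wildness follows once two independent parameters commute with this ring on some composition factor. The difficulty is that a two-parameter family need not have this property, since its second parameter may become visible only after the first has been fixed. We therefore show first that the number of parameters of the self-extensions of a general member grows quadratically with the dimension $d$. Then we show, with a variant of Belitskii's algorithm \cite{Ser00}, that a module in which two parameters are never visible together has only $O(d^{3/2})$ parameters.

Section \ref{sec:notation} fixes conventions, and Section \ref{sec:generic} studies generic fibres. Theorem \ref{thmB} is proved in Section \ref{sec:bt}. The two estimates just described occupy Sections \ref{sec:growth} and \ref{sec:forms}. They are combined in Section \ref{sec:dichotomy} to prove Theorems \ref{thmA} and \ref{thmC}.

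\section{Notation}\label{sec:notation}

Outside Section \ref{sec:bt}, the field $k$ is algebraically closed unless stated otherwise. The algebra $A$ has $g$ generators. Unadorned tensor products are over $k$. Subcategories are full and closed under isomorphisms, and modules are counted up to isomorphism. For a field $K\supseteq k$ put $A_K=A\otimes K$.

A \emphbf{family} over a commutative $k$-algebra $S$ is an $A\otimes S$-module $\M$ which is free of finite rank over $S$. If $S$ is an affine domain with fraction field $K$, then the \emphbf{members} of $\M$ are the modules $\M/\m\M$ for maximal ideals $\m$, and its \emphbf{generic fibre} is $\M\otimes_SK$. In the definition of tameness, $S$ is an affine domain of dimension at most one. For an $S$-module $X$ of finite length, $\M\otimes_SX$ is an iterated extension of the members at the support of $X$.

Let $\X$ be closed. We say that $N\in\modu A_K$ is \emphbf{generically in $\X$} if it is the generic fibre of a family with all members in $\X$. This property is preserved by direct summands and by finite extensions of $K$. By the preceding remark it is also preserved by restricting scalars to a subfield of finite index.

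Let $\Rep_d\subseteq M_d(k)^g$ be the variety of $d$-dimensional $A$-modules, with its action of $G=\GL_d$. For a $G$-stable constructible subset $\Z$, let $\Z_s$ be the union of its orbits of dimension $s$. The \emphbf{number of parameters} of $\Z$ is $p(\Z)=\max_s(\dim\Z_s-s)$. For a morphism $T\to\Rep_d$, $\xi\mapsto M_\xi$, the \emphbf{Kodaira--Spencer map} at $\xi$ is the differential followed by the projection to $\Ext^1_A(M_\xi,M_\xi)$. The kernel of this projection is the tangent space of the orbit.

\begin{lem}\label{parameters}
Let $T\to\Z$ be a morphism from a smooth irreducible variety.
\begin{enumerate}[(i)]
\item If the preimage of each orbit has dimension at most $e$, then $p(\Z)\geq\dim T-e$.
\item On a dense open subset of $T$, the Kodaira--Spencer map has rank at most $p(\Z)$.
\item There is a family with members in $\Z$ whose geometric generic fibre is not defined over any field of transcendence degree less than $p(\Z)$.
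\end{enumerate}
\end{lem}

\begin{proof}
Shrink $T$ so that it maps into one $\Z_s$. The fibres of $G\times T\to\Z_s$ have dimension at most $e+\dim G-s$, which gives (i). The rank of its differential at $(1,\xi)$ is $s$ plus the rank of the Kodaira--Spencer map, which gives (ii). For (iii) take an irreducible affine subvariety of some $\Z_s$ of dimension $p(\Z)+s$. If its geometric generic fibre is defined in transcendence degree $r$, then a dense open subset of it lies in the orbits of a family with $r$-dimensional base. Hence $p(\Z)+s\leq r+s$.
\end{proof}

We write $\Filt_j(M)$ for the constructible set of modules having a filtration with $j$ factors, all isomorphic to $M$. For fixed $j$ and $e$, the condition $p(\Filt_j(M))\geq e$ is a first order condition on the matrix entries of $M$, and so is indecomposability. If such a condition holds at the geometric generic point of a family, it holds on a dense open subset.

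\section{Generic fibres and their endomorphism rings}\label{sec:generic}

This section collects the tools used in all later proofs. Let $k\subseteq L\subseteq K$ be fields, let $N\in\modu A_K$, and put $E=\End_{A_L}(N)$. The ring $E$ contains $K$, in general not centrally, so $N$ has finite length over $E$. Let $V_i$ be the distinct composition factors, and let $J\subseteq E$ be their common annihilator, a nilpotent ideal. The division ring $D_i=\End_E(V_i)$ lies in the matrix ring $\End_K(V_i)$. By Kaplansky's theorem on polynomial identities it is finite dimensional over its centre $Z_i$.

Put $N^*=\Hom_K(N,K)$ and $C=N^*\otimes_{A_L}N$. Then $K$ acts on the first factor of $C$, and $E\supseteq K$ acts on the second. In this way $C$ is a finitely generated $K\otimes_LK$-module. Taking duals with respect to the first action, we have
\[
E=\Hom_K(C,K),\qquad\langle\phi,f\otimes n\rangle=f(\phi n).
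\]
Left and right multiplication by $K$ on $E$ are dual to the first and the second action on $C$. The ideal $J$ is the annihilator of the $K\otimes E$-submodule $C_0\subseteq C$ spanned by the $f\otimes n$ with $n\in N_a$ and $f(N_{a-1})=0$, where $(N_a)$ is a composition series of $N$ over $E$.

A \emphbf{positive primitive formula} over $A_L$ assigns to each $A_L$-module $Y$ a subspace $\{y\in Y^r\mid H(y,y')=0\text{ for some }y'\in Y^{r'}\}$, where $H$ is a fixed matrix over $A_L$. The following facts are standard, compare \cite{CB92,Pre88}.

\begin{lem}\label{density}
\begin{enumerate}[(i)]
\item We have $E/J=\prod_i\End_{D_i}(V_i)$.
\item Every $E$-submodule of $N^r$ is given by a positive primitive formula.
\end{enumerate}
\end{lem}

\begin{proof}
An element of $E$ is a solution of a system of $K$-linear equations in the unknowns $\phi(n)$, $n\in N$. A linear system over a field is solvable as soon as all its finite subsystems are. Prescribing the action on the $V_i$ adds linear equations, so (i) follows from Jacobson's density theorem. For (ii) it suffices to treat a cyclic submodule $Ex$. Add the equations $\phi(x)=y$. The $y$ for which a given finite subsystem is solvable form a $K$-subspace of $N^r$ defined by a positive primitive formula. These subspaces form a directed system with intersection $Ex$, so one of them equals $Ex$.
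\end{proof}

\begin{defn}\label{definable}
A \emphbf{definable functor} $F$ with operators $z_1,\dots,z_r$ consists of positive primitive formulas for two subspaces $U'(Y)$ and $U(Y)$ of $Y$, and for $r$ binary relations. It is defined at $Y$ if $U'(Y)\subseteq U(Y)$ and the relations induce endomorphisms $z_a$ of $F(Y)=U(Y)/U'(Y)$.
\end{defn}

These are special cases of Prest's interpretation functors \cite{GP16}. The class on which $F$ is defined is closed under direct sums and summands and is axiomatised by one sentence. On this class $F$ is additive, and the maps $F(\phi)$ commute with the operators. By Lemma \ref{density}(ii), any subquotient of the $E$-module $N$, with finitely many $E$-linear endomorphisms, is of the form $F(N)$. Isomorphisms between such subquotients are likewise given by formulas.

\begin{lem}\label{spread}
Let $N=\M\otimes_SK$ for a family $\M$ over $S\subseteq K$. Let $F$ be defined at $N$, with coefficients in $A\otimes(L\cap S)$. After inverting an element of $S$, the $S$-module $F(\M)$ is free, and $F(\M\otimes_SX)$ is defined and equal to $F(\M)\otimes_SX$ for every $S$-module $X$. Definable isomorphisms between such functors persist in the same way.
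\end{lem}

\begin{proof}
Only finitely many kernels, images and cokernels of matrices over $S$ are involved. After inverting an element they are all free, and hence commute with $-\otimes_SX$.
\end{proof}

In the next two lemmas $L=k$. An $A_K$-module is \emphbf{constant} if it is of the form $Y\otimes K$ with $Y\in\modu A$.

\begin{lem}\label{constant}
If $D_i=k$ for some $i$, then $N$ has a non-zero constant direct summand.
\end{lem}

\begin{proof}
Lift an idempotent of rank one in $\End_k(V_i)$ to an idempotent $e\in E$. Then $Y=eN$ is finite dimensional over $k$, and $\End_A(Y)$ is local with residue field $k$. Consider the $A_K$-linear maps
\[
Y\otimes K\to N\to\Hom_k(K,Y)=Y\otimes\Hom_k(K,k),
\]
given by multiplication and by $n\mapsto(c\mapsto ecn)$. Their composite is an element of $\End_A(Y)\otimes\Hom_k(K,k)$. Its residue $\iota\in\Hom_k(K,k)$ satisfies $\iota(1)=1$. Compose with a $K$-linear map $\Hom_k(K,k)\to K$ sending $\iota$ to $1$. The result is an automorphism of $Y\otimes K$ which factors through $N$.
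\end{proof}

The field $Z_i$ acts $K$-linearly on $V_i$. We call its finitely many joint eigenvalues $\lambda\colon Z_i\to\overline{K}$ the \emphbf{characters} of $N$.

\begin{lem}\label{invisible}
If $u\in K$ is transcendental over the image of every character, then $[u,J]=J$.
\end{lem}

\begin{proof}
By duality we must show that the two actions of $u$ on $C/C_0$ agree on no element $c\neq0$. Suppose they do. The module $Ec$ has finite length, with composition factors among the $V_i$. The first action of $u$ commutes with $E$, so it restricts to an $E$-endomorphism $v$ of $Ec$. With respect to $K\subseteq E$, this endomorphism has the eigenvalue $u$. Choose an $E[v]$-composition factor on which this eigenvalue occurs. Over $E$ it is isomorphic to some $V_i^r$, so $v$ acts by an element of $M_r(D_i)$ and is algebraic over $Z_i$. A joint eigenvector of $v$ and $Z_i$ shows that $u$ is algebraic over some $\lambda(Z_i)$, a contradiction.
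\end{proof}

\section{Brauer--Thrall theorems}\label{sec:bt}

In this section we prove Theorem \ref{thmB}. The idea is that a definable operator has large Jordan blocks on infinitesimal neighbourhoods in a family.

\begin{thm}\label{brauerthrall}
Let $k$ be any field and let $\X\subseteq\modu A$ be closed. Suppose that $\X$ has infinitely many modules of dimension $d$. Then for each $b$ there is a dimension $d'>b$ in which $\X$ has infinitely many indecomposables.
\end{thm}

\begin{proof}
Work in $\Rep_d$ over $\overline{k}$, and call a point good if it is $k$-rational and represents an object of $\X$. Let $T$ be a minimal closed subset whose good points represent infinitely many modules. Then $T$ is irreducible and its good points are dense. In particular $T$ is defined over $k$. Let $S=\overline{k}[T]$, let $\M$ be the tautological family, and let $N$ be its generic fibre. If $\m$ is good, then $\M/\m^n\M$ is obtained by scalar extension from an object of $\X$.

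The module $N$ is not constant. Otherwise, by the Noether--Deuring theorem, the good points of a dense open subset would represent a single module, contrary to the minimality of $T$. Hence $N$ has a direct summand $N'\neq0$ without non-zero constant summands. By Lemma \ref{constant} there is a definable functor $F$ with $F(N')\neq0$ and with an operator $z$ such that $f(z)$ is invertible on $F(N')$ for every non-zero polynomial $f$ over $\overline{k}$. Localise $S$ so that it is smooth, $N'$ comes from a summand $\M'$ of $\M$, and Lemma \ref{spread} applies. Put $\mathcal{V}=F(\M')$, a free module of rank at most $d$.

The operators $1,z,\dots,z^{bd}$ on $\mathcal{V}$ are linearly independent over $\overline{k}$. By Krull's intersection theorem they remain so on $\mathcal{V}/\m^n\mathcal{V}$ for some $\m$ and $n$. For fixed $n$ these spaces are the fibres of a jet bundle, so the same holds for all $\m$ in a dense open subset. As $z$ has at most $d$ distinct eigenvalues on $\mathcal{V}/\m^n\mathcal{V}=F(\M'/\m^n\M')$, it has a Jordan block of size greater than $b$. Therefore $\M'/\m^n\M'$ has an indecomposable summand $Y_\m$ with $\dim Y_\m\geq\dim F(Y_\m)>b$.

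For good $\m$, the module $Y_\m$ is a summand of the scalar extension of an indecomposable in $\X$. The dimension of the latter exceeds $b$ and is bounded independently of $\m$. So it suffices to show that infinitely many $Y_\m$ occur for good $\m$. If not, some polynomial $f(z)\neq0$ annihilates all these $F(Y_\m)$. Then the determinant of $f(z)$ on $\mathcal{V}$ vanishes on a dense set, which contradicts the choice of $z$.
\end{proof}

\section{Self-extensions in a two-parameter family}\label{sec:growth}

The aim of this section is the following lower bound.

\begin{prop}\label{growth}
Let $K/k$ be finitely generated of transcendence degree at least two, with algebraic closure $\Omega$. Let $N\in\modu A_K$. Assume that $N_\Omega=N\otimes_K\Omega$ is indecomposable, and that the Kodaira--Spencer map $\operatorname{Der}_k(K)\to\Ext^1_{A_K}(N,N)$ is injective. Then there is an integer $b$ with $p(\Filt_{bn}(N_\Omega))\geq n^2$ for all $n\geq1$.
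\end{prop}

Here $p$ is computed over $\Omega$. Adjoining to $k$ all but two elements of a separating transcendence basis, and passing to the algebraic closure of the result, we may assume that the transcendence degree is two. We use the notation of Section \ref{sec:generic} for $E=\End_A(N)$. The Kodaira--Spencer class of a derivation $\partial$ vanishes if and only if some $\theta\in E$ satisfies $[\theta,f]=\partial f$ for all $f\in K$. Since $N$ is not constant, Lemma \ref{constant} shows that each $Z_i$ has transcendence degree one or two over $k$. Lemma \ref{visiblecase} deals with the case where two occurs. Lemmas \ref{squarezero} and \ref{intervals} deal with the remaining case.

\begin{lem}\label{visiblecase}
Proposition \ref{growth} holds if some $Z_i$ has transcendence degree two.
\end{lem}

\begin{proof}
Let $F$ define $V_i$ with algebraically independent operators $z_1,z_2\in Z_i$. After a finite extension of $K$, they have a joint eigenvalue $(\lambda_1,\lambda_2)\in K^2$ on $F(N)$, and $\lambda_1,\lambda_2$ are algebraically independent. Let $V\subseteq F(N)$ be the generalised eigenspace. Let $\widehat{S}$ be the completion of $K\otimes\Omega$ at the kernel of the multiplication map to $\Omega$. It is regular of dimension two, and the elements $x_a=\lambda_a\otimes1-1\otimes\lambda_a$ form a system of parameters. So $\widehat{S}$ is free of finite rank over $O=\Omega[[x_1,x_2]]$.

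For an $O$-module $X$ of finite length, the $A_\Omega$-module $\Phi X=N\otimes_K\widehat{S}\otimes_OX$ is filtered by copies of $N_\Omega$. The generalised eigenspace of $F(\Phi X)$ for $(\lambda_1,\lambda_2)\in\Omega^2$ is $P\otimes_OX$, where $P=V\otimes_K\widehat{S}$. On $P$ we have $y_a:=z_a-1\otimes\lambda_a=x_a+\nu_a$, with commuting nilpotent $O$-linear maps $\nu_a$. Thus $P\otimes_OX$, as a module over $O'=\Omega[[y_1,y_2]]$, is an isomorphism invariant of $\Phi X$. If $\m$ and $\n$ are the maximal ideals of $O$ and $O'$, then for some $l$ and all $j$
\[
\n^{j+l}P\subseteq\m^jP,\qquad\m^{j+l}P\subseteq\n^jP.
\]
Moreover $P$ is free of finite rank over $O'$. Indeed it is a Cohen--Macaulay module over the local ring $O[\nu_1,\nu_2]$, in which $y_1,y_2$ is a system of parameters.

Let $j>l$. The submodules $U$ with $\m^{j+1}O^n\subseteq U\subseteq\m^jO^n$ and $\dim U/\m^{j+1}O^n=n$ form a Grassmannian of dimension $jn^2$. We have $P\otimes_O(O^n/U)=P^n/PU$, the assignment $U\mapsto PU$ is injective, and
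\[
\n^{j+l+1}P^n\subseteq PU\subseteq\n^{j-l}P^n.
\]
An isomorphism $P^n/PU\cong P^n/PU'$ of $O'$-modules lifts to an automorphism of the projective cover $P^n$. Automorphisms congruent to $1$ modulo $\n^{2l+1}$ preserve $PU$. The quotient by this subgroup has dimension $cn^2$, where $c=\dim_\Omega\End_{O'}(P/\n^{2l+1}P)$ does not depend on $j$. Hence each isomorphism class of modules $\Phi(O^n/U)$ occurs on a subset of dimension at most $cn^2$. Take $j=c+l+1$ and apply Lemma \ref{parameters}(i) to a chart of the Grassmannian.
\end{proof}

\begin{lem}\label{squarezero}
Suppose that all $Z_i$ have transcendence degree one. Then there is a separating transcendence basis $t,u$ of $K$ with the following property. For $L=k(u)$, the ring $E'=\End_{A_L}(N)$ has a quotient ring $\Gamma$, of finite left dimension over $K$, with an ideal $\mathfrak{a}$ of square zero which contains an element $\nu\neq0$ commuting with $K$.
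\end{lem}

\begin{proof}
By Tsen's theorem $D_i=Z_i$. As $K$ is not a finite union of proper $k$-subspaces, we can choose $u$ as in Lemma \ref{invisible} with $du\neq0$. Choose $t$ so that $dt,du$ is a basis of the differentials of $K$. The ring $R=K\otimes_LK$ is a finite product of Dedekind domains. The kernel $I$ of $R\to K$ is a maximal ideal with uniformiser $t\otimes1-1\otimes t$.

Put $C'=N^*\otimes_{A_L}N$, so that $E'=\Hom_K(C',K)$. Let $C_{\mathrm{tor}}$ be the torsion submodule of the finitely generated $R$-module $C'$. It is the largest $R$-submodule of finite dimension for either action of $K$. We claim that its annihilator $\mathfrak{d}\subseteq E'$ is a two-sided ideal.

The $R$-module $E'C_{\mathrm{tor}}$ lies in a finite sum of subspaces $f\otimes N$, so it equals $C_{\mathrm{tor}}$. Hence $\mathfrak{d}$ is a right ideal. Also $C_{\mathrm{tor}}$ lies in a finite sum $\sum_aN^*\otimes n_a$, whose annihilator is the left ideal $\mathfrak{l}$ of all elements killing the $n_a$. The two-sided ideal $\mathfrak{l}E'\subseteq\mathfrak{d}$ contains $\mathfrak{l}$. It is therefore the annihilator of a finite dimensional subspace of $C'$. This subspace is an $R$-submodule, so it lies in $C_{\mathrm{tor}}$. Thus $\mathfrak{d}=\mathfrak{l}E'$, proving the claim.

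Put $J'=J\cap E'$. By the choice of $u$, each $V_i$ is a vector space over the field $Z_i(u)$. It is finite dimensional, because the residue fields of the commutative algebra $K[Z_i]\subseteq\End_K(V_i)$ are finite over $Z_i(u)$. So $E'/J'$ has finite left dimension over $K$. This means that the image of $C_0$ in $C'$ is torsion, and so $\mathfrak{d}\subseteq J'$. Let $\mathfrak{j}=J'/\mathfrak{d}$, a nilpotent ideal of $E'/\mathfrak{d}$ of finite length over $R$. If $R/I$ is a composition factor of $\mathfrak{j}$, then it is a submodule of some $\mathfrak{a}=\mathfrak{j}^r/\mathfrak{j}^{r+1}$ with $r\geq1$. In this case $\Gamma=(E'/\mathfrak{d})/\mathfrak{j}^{r+1}$ is as required.

We show that the other case is impossible. In that case $\Ext^1_R(K,\mathfrak{j})=0$. The $R$-module $\mathfrak{d}$ is injective, being dual to the projective module $C'/C_{\mathrm{tor}}$. So $\Ext^1_R(K,J')=0$, that is, every $L$-derivation $K\to J'$ is inner. It follows that every $k$-derivation $\delta\colon K\to J$ is inner. Indeed, by Lemma \ref{invisible} we may assume $\delta(u)=0$, and then $\delta(uf)=\delta(fu)$ shows that $\delta$ takes values in $J'$. Applying this to $f\mapsto[\theta,f]-\partial f$, we obtain:
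\begin{itemize}
\item[$(*)$] If $\partial\in\operatorname{Der}_k(K)$ and $\theta\in E/J$ satisfy $[\theta,f]=\partial f$ for all $f\in K$, then $\theta$ lifts to an element of $E$ with the same property.
\end{itemize}

For $\partial=0$ this says that $\End_{A_K}(N)\to\prod_i\End_{Z_i\otimes K}(V_i)$ is surjective. As $N_\Omega$ is indecomposable, the source is local, and its residue ring is a purely inseparable field extension of $K$. So there is only one factor $V=V_1$, and it is indecomposable over the Dedekind domain $Z\otimes K$, where $Z=Z_1$. Hence $V\cong(Z\otimes K)/\mathfrak{p}^r$, where the residue field of $\mathfrak{p}$ is purely inseparable over $K$.

Let $z$ be a separating variable of $Z$. Its minimal polynomial modulo $\mathfrak{p}$ has the form $z^q-c$ with $c\in K$. This element is a uniformiser at $\mathfrak{p}$, since $Z/k(z)$ is separable. Choose $\partial\neq0$ with $\partial c=0$. Then $1\otimes\partial$ preserves $\mathfrak{p}^r$ and induces a $Z$-linear map $\theta$ on $V$ as in $(*)$. So the Kodaira--Spencer class of $\partial$ vanishes, a contradiction.
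\end{proof}

\begin{lem}\label{intervals}
Proposition \ref{growth} holds in the situation of Lemma \ref{squarezero}.
\end{lem}

\begin{proof}
We keep $R$ and $I$ from the last proof. Let $m=\dim_K\Gamma$ and let $\pi=[t,-]$, a left $K$-linear operator on $\Gamma$. Since $\pi\nu=0$, the Fitting decomposition gives a $K$-linear form $\ell$ on $\Gamma$ with $\ell(\nu)=1$ and $\ell\pi^m=0$.

\emph{Step 1: Jordan blocks.} Let $\langle a,b\rangle=x^ak[x]/x^{b+1}k[x]$, a graded $k[x]$-module. Put $h=4m^3+1$ and
\[
X'=\bigoplus_{i=1}^h\langle-3m(h+i),\,3mi\rangle^n,\qquad X''=\bigoplus_{i=1}^h\langle-3mi,\,3m(h+i)\rangle^n.
\]
Denote the $hn$ displayed summands of these modules by $X'_\alpha$ and $X''_\beta$. Each of them contains $x^0$. Let $w_{\beta\alpha}\colon X'_\alpha\to X''_\beta$ send $x^0$ to $x^0$ and the other basis vectors to zero. For $0\leq s<m$, the rule $x^a\mapsto\binom{a}{s}x^{a-s}$ induces linear maps $\partial_s\colon X''_\beta\to X'_\alpha$. They satisfy $\partial_sx-x\partial_s=\partial_{s-1}$, where $\partial_{-1}=0$.

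Let $w\colon\langle a,b\rangle\to\langle a',b'\rangle$ be $k$-linear of degree $e$, with $(\ad x)^mw=0$. Then $w$ is determined by its values on $x^a,\dots,x^{a+m-1}$. So these maps form a space of dimension at most $m$, and $w\neq0$ forces $e>a'-a-m$. Transposing, we see that it also forces $e>b'-b-m$. Consequently there are no such non-zero maps of degree less than $m$ between summands of $X'$ with different $i$. For equal $i$ they have $-m<e<m$. The same is true of $X''$. Writing $\mathcal{D}',\mathcal{D}''$ for the kernels of $(\ad x)^m$ on $\End_k(X')$ and $\End_k(X'')$, we get
\begin{equation}\label{fewoperators}
\dim\mathcal{D}'_{<m}+\dim\mathcal{D}''_{<m}\leq4m^2hn^2.
\end{equation}

\emph{Step 2: the family.} Let $X=X'\oplus X''$ and $Y=N\otimes X$, so that $\End_{A_L}(Y)=E'\otimes\End_k(X)$. Since $K/L(t)$ is separable, there is a unique homomorphism of $L$-algebras $\sigma\colon K\to K[[x]]$ with $\sigma(t)=t+x$ which is the identity modulo $x$. It makes $Y'=N\otimes X'$ and $Y''=N\otimes X''$ into $A_K$-modules filtered by copies of $N$. For an $L$-derivation
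\[
\xi\colon K\to E'\otimes\Hom_k(X',X''),
\]
where $K$ acts on both sides through $\sigma$, the map $\sigma+\xi$ makes $Y$ into an $A_K$-module $Y_\xi$. It is an extension of $Y'$ by $Y''$, whose class depends $K$-linearly on $\xi$.

Write $\overline{\xi}$ for the image of $\xi(t)$ in $\Gamma\otimes\Hom_k(X',X'')$. There are derivations $\xi_{\beta\alpha}$ with $\overline{\xi}_{\beta\alpha}=\nu\otimes w_{\beta\alpha}$. To see this, recall that $L$-derivations are $R$-linear maps on $I$. The $R$-module $K\nu\otimes\Hom_k(X',X'')$ is killed by a power of $I$, so a derivation into it can take any value at $t$. This derivation lifts to $E'\otimes\Hom_k(X',X'')$ because $I$ is projective.

Let $\Xi$ be the $K$-span of the $\xi_{\beta\alpha}$. For $\xi=\sum\sigma(f_{\beta\alpha})\xi_{\beta\alpha}$ we have
\begin{equation}\label{leadingterm}
\overline{\xi}\in\sum f_{\beta\alpha}\nu\otimes w_{\beta\alpha}+K\nu\otimes\Hom_k(X',X'')_{>0}.
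\end{equation}
Choosing cocycles linearly, we obtain a morphism from the affine space $\Xi\otimes_K\Omega$ to $\Filt_{bn}(N_\Omega)$, where $b=(\dim X)/n$ is independent of $n$. The $K$-rational points of this space are dense. By Lemma \ref{parameters}(ii), it suffices to show that the Kodaira--Spencer map has rank at least $n^2$ at every $\xi\in\Xi$.

\emph{Step 3: the rank.} Put $\mathsf{d}=\pi\otimes1+1\otimes\ad x$. Define a left $K$-linear map $\tau\colon\Gamma\otimes\Hom_k(X',X'')\to M_{hn}(K)$ by
\[
\tau(\gamma\otimes w)_{\beta\alpha}=\sum_{s=0}^{m-1}(-1)^s\,\ell(\pi^s\gamma)\tr(\partial_sw^{\beta\alpha}),
\]
where $w^{\beta\alpha}\colon X'_\alpha\to X''_\beta$ is the component of $w$. As $\tr(\partial_s[x,w^{\beta\alpha}])=\tr(\partial_{s-1}w^{\beta\alpha})$ and $\ell\pi^m=0$, the sum for $\tau\mathsf{d}$ telescopes to zero. Also $\tau$ kills the terms with $w$ of degree at least $m$. By \eqref{leadingterm}, the map $\eta\mapsto\tau(\overline{\eta})$ is a $K$-linear isomorphism $\Xi\to M_{hn}(K)$.

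The Kodaira--Spencer class of $\eta\in\Xi$ at $\xi$ is represented by $Y\oplus Y$, with $K$ acting by $\left(\begin{smallmatrix}\sigma+\xi&\eta\\0&\sigma+\xi\end{smallmatrix}\right)$. Suppose that it vanishes. Then $\eta=[\sigma+\xi,\phi]$ for some $\phi\in E'\otimes\End_k(X)$. Evaluating at $t$ and passing to $\Gamma$ gives
\[
\overline{\eta}=\mathsf{d}\phi+[\overline{\xi},\phi].
\]
Modulo $\mathfrak{a}$ we get $\mathsf{d}\phi=0$, and hence $\pi^s\phi=(-\ad x)^s\phi$ for all $s$. This vanishes for large $s$, and therefore for $s=m$. So modulo $\mathfrak{a}$, the two diagonal blocks of $\phi$ agree with elements $\phi'\in\Gamma\otimes\mathcal{D}'$ and $\phi''\in\Gamma\otimes\mathcal{D}''$. Using $\mathfrak{a}^2=0$ and $\tau\mathsf{d}=0$, we find
\[
\tau(\overline{\eta})=\tau(\overline{\xi}\phi'-\phi''\overline{\xi}).
\]
By \eqref{leadingterm}, the element $\overline{\xi}$ commutes with $K\otimes1$ and has no terms of negative degree. So the right hand side is a $K$-linear function of the components of $\phi'$ and $\phi''$ of degree less than $m$. By \eqref{fewoperators}, the kernel of the Kodaira--Spencer map has dimension at most $4m^3hn^2$. Its rank is thus at least $(h-4m^3)hn^2\geq n^2$.
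\end{proof}

This completes the proof of Proposition \ref{growth}.

\section{Canonical forms and visible parameters}\label{sec:forms}

In this section we prove the upper bound. The reduction steps are those of Belitskii's algorithm, see \cite{Ser00}, except that we treat a whole radical layer at once whenever possible. This is what makes it possible to count the parameters.

\begin{prop}\label{twoscalars}
Let $K\supseteq k$ be algebraically closed and let $N\in\modu A_K$ have dimension $d$. At least one of the following holds.
\begin{enumerate}[(i)]
\item $N$ is defined over a subfield of transcendence degree at most $(g+4)d^{3/2}$ over $k$.
\item There are a field $k\subseteq L\subseteq K$, elements $\lambda_1,\lambda_2\in K$ algebraically independent over $L$, and a non-zero subquotient of the $\End_{A_L}(N)$-module $N$ on which this ring commutes with $\lambda_1$ and $\lambda_2$.
\end{enumerate}
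\end{prop}

\begin{proof}
Assume that (ii) fails. Let $N=K^d$ be given by $\rho\in M_d(K)^g$. A \emph{stage} consists of an algebraically closed field $k\subseteq L\subseteq K$, a subalgebra $\E\subseteq M_d(L)$, an $\E$-subbimodule $W\subseteq M_d(L)^g$ and a tuple $\rho^0\in M_d(L)^g$ such that
\begin{equation}\label{stage}
[\E,\rho^0]\subseteq W,\qquad\rho\in\rho^0+W_K,\qquad\End_{A_L}(N)\subseteq\E\otimes_L\End_L(K).
\end{equation}
Here subscripts on $\E$ and $W$ denote scalar extension. These conditions are preserved when $\rho$ is conjugated by a unit of $\E_K$. We start with $L=k$, $\E=M_d(k)$, $W=M_d(k)^g$ and $\rho^0=0$. If $W=0$, then $N$ is defined over $L$.

\emph{Step 1: the quiver of a stage.} Suppose $W\neq0$. Write $\E=\mathcal{S}\oplus\mathfrak{r}$, where $\mathfrak{r}$ is the radical and $\mathcal{S}=\prod_i\End_L(U_i)$. Derivations $\mathcal{S}\to W$ are inner, so after changing $\rho^0$ by an element of $W$ we have $[\mathcal{S},\rho^0]=0$. Put $W^1=\mathfrak{r}W+W\mathfrak{r}$ and $W^2=W^1+[\mathfrak{r},\rho^0]$. Choose a decomposition of $\mathcal{S}$-bimodules
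\[
W/W^1=W^2/W^1\oplus\bigoplus_\alpha\Hom_L(U_{s(\alpha)},U_{t(\alpha)}).
\]
We view the indices $i$ and $\alpha$ as the vertices and arrows of a quiver. Conjugation by $1+j$, with $j\in\mathfrak{r}_K$, changes $\rho$ by $[j,\rho^0]$ modulo $W^1_K$. So we may assume that $\rho-\rho^0$ has no component in $(W^2/W^1)_K$. Its other components are $K$-linear maps $w_\alpha\colon U_{s(\alpha)}\otimes_LK\to U_{t(\alpha)}\otimes_LK$.

Let $\phi\in\End_{A_L}(N)$ have the component $\overline{\phi}$ in $\mathcal{S}\otimes_L\End_L(K)$. Reading $[\phi,\rho]=0$ modulo $W^2\otimes_L\End_L(K)$, we see that $\overline{\phi}$ commutes with all $w_\alpha$. Each $U_i\otimes_LK$ is a subquotient of $N$ on which $\phi$ acts through $\overline{\phi}$. Since (ii) fails, the scalar loops $w_\alpha$ at any one vertex generate a field of transcendence degree at most one over $L$.

\emph{Step 2: the next stage.} Choose a set $B$ of arrows and a field $L'$ as follows.
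\begin{enumerate}[(a)]
\item If $w_\alpha\neq0$ for some $\alpha$ which is not a loop, let $B=\{\alpha\}$ and $L'=L$.
\item Otherwise, if some loop $w_\alpha$ is not scalar, let $B=\{\alpha\}$. Let $L'$ be the algebraic closure of the field obtained by adjoining the eigenvalues of $w_\alpha$ to $L$.
\item Otherwise let $B$ consist of all arrows. Let $L'$ be the algebraic closure of the field obtained by adjoining all scalar loops to $L$.
\end{enumerate}
After conjugating by a unit of $\mathcal{S}_K$ into rank or Jordan normal form, the $w_\alpha$ with $\alpha\in B$ are defined over $L'$. Add lifts of them in $W_{L'}$ to $\rho^0$, and call the result $\rho^1$. Let $W'\subseteq W_{L'}$ be the preimage of the sum of the summands indexed by arrows outside $B$. Put $\E'=\{a\in\E_{L'}\mid[a,\rho^1]\in W'\}$.

Then $(L',\E',W',\rho^1)$ is a stage. The first two conditions in \eqref{stage} hold by construction. The third follows from $[\phi,\rho^1]=-[\phi,\rho-\rho^1]$ for $\phi\in\End_{A_{L'}}(N)$. As $\dim W'<\dim W$, the process ends with $W=0$.

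\emph{Step 3: the count.} After extending scalars to $K$, we have chains $\E_0\supseteq\E_1\supseteq\cdots$ and $W_0\supset W_1\supset\cdots$. Choose composition series of $K^d$ over the $\E_s$, each refining the previous one.

In a step of type (b), the image of $\E_{s+1}$ in the semisimple quotient of $\E_s$ centralises $w_\alpha$. If $w_\alpha$ has $e$ distinct eigenvalues, then the length of the composition series grows by at least $\max(e-1,1)\geq e/2$. These steps therefore add at most $2d$ to the transcendence degree.

In a basis adapted to the last composition series, the radicals of all $\E_s$ are strictly upper triangular. A step of type (c) replaces $W$ by $\mathfrak{r}W+W\mathfrak{r}$, so it raises the lowest diagonal on which $W$ is supported. Hence there are fewer than $2d$ such steps. Each of them adds at most one to the transcendence degree for every vertex carrying a loop. Call a vertex $i$ small if the multiplicity of $U_i$ in $L^d$ is at most $\sqrt{d}$. A stage has at most $\sqrt{d}$ other vertices, and these contribute at most $2d^{3/2}$ in total.

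It remains to count the small vertices. By descending induction, choose complete sets $\mathcal{P}_s$ of primitive orthogonal idempotents in $\E_s$ such that $\mathcal{P}_s$ refines $\mathcal{P}_{s+1}$. The rank of $e\in\mathcal{P}_s$ is the multiplicity of the corresponding vertex. Let $Q$ be the sum of the spaces $eM_d(K)^ge$ over all $e\in\bigcup_s\mathcal{P}_s$ of rank at most $\sqrt{d}$. The maximal ones among these idempotents are orthogonal, so $\dim Q\leq gd^{3/2}$. In a step of type (c), each small vertex carrying a loop gives a non-zero subspace $e(W_s/W_{s+1})e$ of $(Q\cap W_s)/(Q\cap W_{s+1})$. These subspaces are independent for distinct vertices. So the small vertices contribute at most $\dim Q$ in total.

Altogether the transcendence degree is at most $2d+2d^{3/2}+gd^{3/2}$, which gives (i).
\end{proof}

\section{The dichotomy}\label{sec:dichotomy}

We now turn two visible parameters into a representation embedding, and deduce Theorems \ref{thmA} and \ref{thmC}. Put $O=k[[x,y]]$.

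\begin{lem}\label{embedding}
Let $\X$ be closed, let $K=k(\lambda_1,\lambda_2)$ be a rational function field, and let $N\in\modu A_K$ be generically in $\X$. Suppose that $E=\End_A(N)$ acts $K$-linearly on a composition factor $V$ of $N$. Then there are a family $\N$ over $O$ with closed fibre in $\X$, a definable functor $F$ with two operators, and $m\geq1$ such that:
\begin{enumerate}[(i)]
\item $F(\N\otimes_OX)\cong X^m$ as $k[x,y]$-modules, for every $O$-module $X$;
\item $\N\otimes_OX$ is indecomposable for every indecomposable $X$ of finite length.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ define $V$, with multiplication by $\lambda_1$ and $\lambda_2$ as operators. Below we choose a finite separable extension $K'/K$ and a summand $N'$ of $N\otimes_KK'$ with $F(N')\neq0$. We spread $N'$ out to a family $\M$ with members in $\X$, over an affine domain $S$ which is \'etale over $k[\lambda_1,\lambda_2]$, so that Lemma \ref{spread} applies. The completion of $S$ at a closed point is $O$, with $x=\lambda_1-c_1$ and $y=\lambda_2-c_2$ for some $c_1,c_2\in k$. Put $\N=\M\otimes_SO$. After subtracting $c_1$ and $c_2$ from the operators, (i) holds. It remains to make the choices so that (ii) holds. Let $X$ be indecomposable of finite length.

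\emph{Characteristic zero.} Choose $N'$ absolutely indecomposable, and let $\rho$ be its tuple of matrices. Take a basis adapted to the subquotient $F(N')$ in which $\End_{A_{K'}}(N')$ is upper triangular with constant diagonal. Then the linear forms $\phi_{ij}$ for $i>j$, and $\phi_{ii}-\phi_{11}$, are linear combinations of the entries of $[\phi,\rho]$. We may assume that the coefficients lie in $S$.

Let $\phi=(\phi_{ij})$ be an idempotent endomorphism of $\N\otimes_OX$, where $\phi_{ij}\in\End_k(X)$. Form the same combinations of the equations $[\phi,\rho]=0$ and take traces. Since $\tr(s\psi)=\tr(\psi s)$, we find that the matrix $(\tr\phi_{ij}/\dim X)$ is upper triangular with a constant diagonal entry $c$. The block $F(\phi)$ is an idempotent in $M_m(\End_O(X))$. On the local algebra $\End_O(X)$ the normalised trace is the residue homomorphism. So the corresponding block of the matrix of normalised traces is idempotent, and $c\in\{0,1\}$. Finally $\tr\phi=c\dim(\N\otimes_OX)$, and hence $\phi=c$.

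\emph{Positive characteristic.} Let $D=\End_E(V)$ and $B=\End_D(V)$. Then $B$ is a direct factor of $E/J$, and it is a finite dimensional simple algebra with $K$ in its centre. Let $I$ be the diagonal ideal of the noetherian ring $K\otimes K$. In the notation of Section \ref{sec:generic}, an element of $B$ is a linear form on $C_0$ which kills $IC_0$. By the Artin--Rees lemma, $I^qC\cap C_0\subseteq IC_0$ for a large power $q$ of the characteristic. So the form extends to $C/I^qC$, and the resulting element of $E$ commutes with $K^q$. We replace $\lambda_a$ by $\lambda_a^q$ and $K$ by $K^q$, which does not change $E$ or $V$. Now the image of $\End_{A_K}(N)$ in $E/J$ contains $B$.

Choose $K'/K$ finite separable and an idempotent $e_0\in B\otimes_KK'$ such that $e_0(B\otimes_KK')e_0$ is a purely inseparable field extension of $K'$. This is possible because separably closed fields have trivial Brauer group. Lift $e_0$ to an idempotent of $\End_{A_K}(N)\otimes_KK'$, and let $N'$ be its image.

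A composition series of $N$ over $E$ is given by formulas. On $N'$, each of its subquotient functors either vanishes or is definably isomorphic to $F$. By Lemma \ref{spread} we may assume that the same holds on $\N\otimes_OX$. Thus the kernel of $F$ on $\End_A(\N\otimes_OX)$ is nilpotent.

Add a $K$-basis of $D$ to the operators of $F$. The commutant of all the operators in $\End_{K'}(F(N'))$ is $e_0(B\otimes_KK')e_0$. After localising $S$, their commutant $H$ in $\End_S(F(\M))$ is compatible with base change. It is commutative, and each of its elements has a power in $S$, with exponent a power of the characteristic. Now $F$ maps $\End_A(\N\otimes_OX)$ into $H\otimes_S\End_O(X)$. This algebra is local, since it is generated over the local algebra $\End_O(X)$ by central nilpotent elements. As the kernel is nilpotent, $\N\otimes_OX$ is indecomposable.
\end{proof}

\begin{thm}\label{dichotomy}
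A closed subcategory $\X\subseteq\modu A$ is wild if and only if it is not tame. In this case there is a bimodule $\mathcal{W}$ as in the definition of wildness which has properties (i) and (ii) of Theorem \ref{thmA}.
\end{thm}

\begin{proof}
If $\X$ is wild, the one-dimensional $\Sigma$-modules give a plane of pairwise non-isomorphic indecomposables in $\X$. By Lemma \ref{parameters}(i) their orbits form a set with at least two parameters. So they do not occur in finitely many one-parameter families, and $\X$ is not tame. From now on assume that $\X$ is not tame.

\emph{Step 1: a module with many self-extensions.} Call a point of $\Rep_d$ good if it represents an indecomposable in $\X$. For a suitable $d$, choose a minimal closed $G$-stable subset $T$ whose good points do not occur in finitely many families with at most one parameter. Then $T$ is irreducible and its good points are dense. Through a smooth point of $T$ with orbit of maximal dimension, choose a smooth irreducible affine subvariety $T'$ whose tangent space is complementary to that of the orbit. After shrinking $T'$, this holds at all its points. Then the Kodaira--Spencer maps of $T'$ are injective and $G\times T'\to T$ is open. So the good points are dense in $T'$, and $\dim T'\geq2$ by minimality.

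It follows that Proposition \ref{growth} applies to the generic fibre over $T'$. Let $b$ be the resulting integer and choose $n$ with $n^2>(g+4)(bnd)^{3/2}$. By the last paragraph of Section \ref{sec:notation}, there is a good point $M$ with $p(\Filt_{bn}(M))\geq n^2$. The direct summands of the iterated self-extensions of $M$ form a closed subcategory of $\X$. We replace $\X$ by it, which takes care of Theorem \ref{thmA}(i).

\emph{Step 2: two visible parameters.} Take a family with members in $\Filt_{bn}(M)$ as in Lemma \ref{parameters}(iii). Its geometric generic fibre satisfies Proposition \ref{twoscalars}(ii), for some $L$, $\lambda_1$ and $\lambda_2$. By Lemmas \ref{density} and \ref{spread} we obtain affine domains $S_0\subseteq L$ and $S\supseteq S_0[\lambda_1,\lambda_2]$, a family $\M$ over $S$ with members in $\X$, and a definable functor $F$ with coefficients in $A\otimes S_0$. Here $F(\M)$ is free and non-zero, is compatible with base change, and has two operators acting as $\lambda_1$ and $\lambda_2$.

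The morphism $\operatorname{Spec}S\to\operatorname{Spec}S_0\times\mathbb{A}^2$ is dominant. Hence the fibre over some closed point of $\operatorname{Spec}S_0$ contains an irreducible surface dominating $\mathbb{A}^2$. Restrict $\M$ to this surface, so that the coefficients of $F$ specialise to $A$. Its generic fibre, viewed over the subfield $k(\lambda_1,\lambda_2)$ of finite index, satisfies the hypotheses of Lemma \ref{embedding}. Let $\N$, $F$ and $m$ now be as in that lemma.

\emph{Step 3: the free algebra.} We use the classical reduction to commuting matrices, which goes back to Gelfand and Ponomarev \cite{GP69}. For a $\Sigma$-module $X$, let $\widetilde{X}=X^4$ be the $O$-module with
\[
x=\begin{pmatrix}0&0&0&0\\0&0&0&0\\1&0&0&0\\0&a&b&0\end{pmatrix},\qquad
y=\begin{pmatrix}0&0&0&0\\1&0&0&0\\0&0&0&0\\0&1&a&0\end{pmatrix}.
\]
Then $X$ is recovered by formulas as $y^2\widetilde{X}$, with $a(y^2v)=xyv$ and $b(y^2v)=x^2v$. An endomorphism of $\widetilde{X}$ which vanishes on $y^2\widetilde{X}$ has image in $\ker y^2=(x,y)\widetilde{X}$, so it is nilpotent. Hence $X\mapsto\widetilde{X}$ preserves indecomposability.

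Put $\mathcal{W}=\N\otimes_O\widetilde{\Sigma}$. By Lemma \ref{embedding}, the functor $\mathcal{W}\otimes_\Sigma-$ maps $\modu\Sigma$ into $\X$ and preserves indecomposability. The definable functor $y^2F$, with the operators $a$ and $b$ just described, sends $\mathcal{W}\otimes_\Sigma X$ to $X^m$. This is Theorem \ref{thmA}(ii). By the Krull--Schmidt theorem it also shows that $\mathcal{W}\otimes_\Sigma-$ reflects isomorphism classes.
\end{proof}

\begin{cor}\label{undecidable}
If $\modu A$ is wild, then the first order theory of $A$-modules is undecidable. This holds already for the sentences involving only a fixed finite subset of $A$.
\end{cor}

\begin{proof}
We encode a word problem, as is customary, see \cite{Pre88}. Let $\Pi$ be a finitely presented monoid on two generators with unsolvable word problem, and write $k\Pi=\Sigma/(r_1,\dots,r_s)$. Let $\mathcal{W}$ and $F$ be as in Theorem \ref{thmA}(ii). For words $v$ and $w$, consider the following sentence about an $A$-module $Y$: if $F(Y)$ is defined and annihilated by $r_1,\dots,r_s$, then it is annihilated by $v-w$. This sentence is computable from $v$ and $w$. It holds in all modules if $v=w$ in $\Pi$. Otherwise it fails in $\mathcal{W}\otimes_\Sigma k\Pi$.
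\end{proof}

We return to the categories from which we started.

\begin{cor}
The conclusions of Theorem \ref{thmA}, and over an arbitrary field those of Theorem \ref{thmB}, hold for:
\begin{enumerate}[(i)]
\item $\Mono(\Lambda)$, for every generalised species $\Lambda$ on a finite quiver;
\item $\Gproj A$, for every finite dimensional algebra $A$.
\end{enumerate}
\end{cor}

\begin{proof}
Representations of $\Lambda$ are modules over its tensor algebra, which is finitely generated. The source of $M_{\mathtt{i},\mathrm{in}}$ is a right exact functor of $M$ and its target is exact. By the snake lemma its kernel is a half exact functor, so $\Mono(\Lambda)$ is closed. It is well known that $\Gproj A$ is closed, see \cite{Che17}.
\end{proof}

The full second Brauer--Thrall conjecture fails for closed subcategories, as the preprojective Kronecker modules show. For Gorenstein projective modules, Theorem \ref{thmB} reduces it to the following question, which we leave open.

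\begin{q}
Let $A$ be a finite dimensional algebra over an algebraically closed field, with infinitely many indecomposable Gorenstein projective modules. Must infinitely many of them have the same dimension?
\end{q}

\end{document}
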